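# An Ornstein theorem for infinite tensor products of von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a type I factor, or a finite direct sum of type I factors, with a faithful normal state $\varphi$. A countable group $G$ acts by translation on $\overline{\bigotimes}_G(N,\varphi)$. We classify these actions up to conjugacy for a class of groups that includes all infinite amenable groups, free groups and surface groups. For factor bases, the complete invariant consists of the entropy of $\varphi$ and the group generated by the ratios of its eigenvalues. This answers Vaes and Verraedt's question about a noncommutative Ornstein theorem for all type I factor bases, and their question about invariance of entropy for all treeable groups.

## 1. Introduction

Ng [Ng] showed that an infinite algebraic tensor product splits into sectors, indexed by the classes of the relation "$x_i=y_i$ for all but finitely many $i$". The algebra of finitely supported tensors acts on each Hilbert space sector, and its weak closures are von Neumann's infinite tensor products [vN].

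What does such a product remember about its factors? As an algebra, it remembers very little [AW]. If the index set is a group and we keep the translation action, the question becomes the noncommutative Bernoulli isomorphism problem. We approach it by constructing equivariant isomorphisms of the finite-change relation itself.

A *base* is a pair $(N,\varphi)$, where $N=\bigoplus_c B(\ell^2A_c)$ is a finite direct sum, each $A_c$ is finite or countable, and $\varphi$ is a faithful normal state. We take the density of $\varphi$ to be diagonal, with eigenvalues $\pi_c\,p_c(a)$ for probability vectors $\pi$ and $p_c$. With $H$ denoting Shannon entropy, put
$$S_Z(\varphi)=H(\pi),\qquad S(\varphi)=H(\pi)+\sum_c\pi_cH(p_c)\in[0,\infty],$$
$$\Gamma(\varphi)=\big\langle\, p_c(a)/p_c(a') : a,a'\in A_c,\ \text{all } c\,\big\rangle\le\mathbb R_{>0}.$$
Write $(N,\varphi)^G$ for $\overline{\bigotimes}_G(N,\varphi)$ with its translation action.

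### Previous results

- For abelian bases, equal entropy implies conjugacy. This is due to Ornstein [O] for $\mathbb Z$, Ornstein–Weiss [OW] for infinite amenable groups, and Seward [Se] for all countably infinite groups. Bowen [B1, B2] proved that finite base entropy is an invariant over free groups and over sofic groups.
- Connes and Størmer [CS] raised the conjugacy problem for shifts with finite-dimensional tracial bases. Their entropy, extended in [CNT], shows that $S(\varphi)$ is an invariant for $G=\mathbb Z$.
- Vaes and Verraedt [VV, §1] suggested that, for amenable factor bases with almost periodic states, $(S,\Gamma)$ is a complete invariant over large classes of groups. They stated two open problems. Is entropy an invariant for, say, sofic groups? Do equal entropy and equal $\Gamma$ imply conjugacy, even for $\mathbb Z$?
- The strongest isomorphism theorem I know is the recent one of Nicoara and Popa [NP]. For $G=\mathbb Z$ and matrix bases, they classify by entropy the restrictions of the shifts to the II$_1$ centralizers of the product states. This does not classify the shifts on the tensor products themselves, where $\Gamma$ is a further invariant. They also note that their conjugacy cannot be induced to larger groups.

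### New results

**Theorem A.** *Let $G$ be a countable group containing an infinite amenable subgroup. If two bases have the same triple $(S,S_Z,\Gamma)$, their Bernoulli actions are conjugate. The conjugacy can be chosen to preserve the product states and the diagonal Cartan subalgebras.*

A countable group $Q$ is *treeable* if there is a random tree with vertex set $Q$ whose law is invariant under left translation. Examples include amenable groups, free groups of any countable rank, $SL_2(\mathbb Z)$ and surface groups [Ga].

**Theorem B.** *Let $G$ be a countably infinite group with an amenable normal subgroup $G_0$ such that $G/G_0$ is treeable. If $(N,\varphi)^G$ and $(P,\psi)^G$ are conjugate, the two bases have the same triple $(S,S_Z,\Gamma)$.*

**Corollary 1.** *The triple $(S,S_Z,\Gamma)$ is a complete conjugacy invariant over every group satisfying both hypotheses. These include all infinite amenable groups, all nontrivial free groups, all infinite surface groups, and their direct products with amenable groups.*

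For example, the states on $M_6$ and $M_7$ with eigenvalues
$$\left(\tfrac12,\tfrac14,\tfrac1{16},\tfrac1{16},\tfrac1{16},\tfrac1{16}\right),\qquad \left(\tfrac12,\tfrac14,\tfrac18,\tfrac1{32},\tfrac1{32},\tfrac1{32},\tfrac1{32}\right)$$
give conjugate shifts on the Powers factor of type III$_{1/2}$. On the other hand, the tracial Bernoulli actions of $\mathbb F_2$ with bases $M_2$ and $M_3$ are not conjugate, although their crossed products are isomorphic [VV, Theorem A].

Our proof does not use [NP]. It also extends their isomorphism theorem to all infinite amenable groups and to infinite-dimensional bases.

**Corollary 2.** *If $G$ is infinite and amenable, type I factor bases of equal entropy, finite or infinite, give conjugate actions on the centralizers of the product states.*

We do not settle invariance for all sofic groups, and we do not treat bases that are not of type I.

**Methods.** For Theorem A we repeatedly invert a finite block code while keeping its action on finite changes. Markers and the marriage lemma come from Ornstein [O] and Keane–Smorodinsky [KS].

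For Theorem B we place one tensor decomposition in the algebra and the other in its commutant. We then evaluate a tree functional, modelled on Bowen's $f$-invariant [B1, B3], on their mutual information. A related use of mutual information occurs in the index theory of quantum spin chains [RWW].

## 2. An isomorphism theorem for finite changes

In Sections 2–6, $G$ is countably infinite and amenable unless stated otherwise.

An *environment* is an ergodic shift-invariant probability measure on $\Sigma^G$, with $\Sigma$ finite, such that either $|\Sigma|=1$ or the action is essentially free. Let $\pi_i>0$ be the probability that $\omega_e=i$.

For each $i\in\Sigma$, let $p_i$ be a strictly positive probability vector on a finite or countable alphabet $A_i$. We take these alphabets to be disjoint. Let $(X,\mu)$ be the space of pairs $(\omega,x)$ where, given the environment $\omega$, the letters $x_g\in A_{\omega_g}$ are independent with laws $p_{\omega_g}$. Put
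$$h_p=\sum_i\pi_iH(p_i),\qquad \Gamma_p=\langle p_i(a)/p_i(a')\rangle .$$
Define $(Y,\nu)$, $h_q$ and $\Gamma_q$ in the same way, using alphabets $(B_i,q_i)$ over the same environment.

We usually suppress $\omega$. For a finite set $T$ with an environment pattern, write $A^T=\prod_{g\in T}A_{\omega_g}$. The *weight* $p(x)$ of a word $x\in A^T$ is its product probability.

An *edit* changes finitely many letters and fixes the environment. If $x'$ is an edit of $x$, we record the change by the finite formal sum
$$x'-x=\sum_g\big([g,x'_g]-[g,x_g]\big).$$
For a subgroup $\Lambda\le\mathbb R_{>0}$, it is a *$\Lambda$-edit* if $\prod_g p(x'_g)/p(x_g)\in\Lambda$. The $\Lambda$-edits define a countable nonsingular equivalence relation $\mathcal R_X^\Lambda$.

**Theorem C.** *Suppose $h_p=h_q=h\in(0,\infty]$ and $\Lambda\le\Gamma_p\cap\Gamma_q$. There is an equivariant measure-space isomorphism $\theta:X\to Y$ that fixes the environment and carries $\mathcal R_X^\Lambda$ onto $\mathcal R_Y^\Lambda$, modulo null sets.*

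**Proof of Theorem A and Corollary 2, assuming Theorem C.** First let $G$ be amenable. The centres of the two tensor products are classical Bernoulli shifts of equal entropy $S_Z$. Identify them by [OW], and record both central labels at each site. This gives an environment, which is either trivial or free.

The two conditional entropies both equal $h=S-S_Z$. If $h=0$, the algebras equal their centres and we are done. Otherwise apply Theorem C with $\Lambda=\Gamma$, so that every edit is a $\Lambda$-edit.

The Feldman–Moore algebra [FM] of the relation of all edits is $(N,\varphi)^G$. One-site edits give the matrix units, $L^\infty(X)$ is the diagonal, and $\mu$ gives the product state. Hence $\theta$ induces the required conjugacy.

The centralizer of the product state is the algebra of $\mathcal R^{\{1\}}_X$. So the choice $\Lambda=\{1\}$ proves Corollary 2.

For general $G$ we co-induce, as in Stepin [St]. Let $G_1\le G$ be infinite and amenable, and take a state-preserving conjugacy over $G_1$. Translate it by $g$ to the tensor product over $gG_1$. Equivariance makes the result independent of the coset representative. The tensor product of these maps over $G/G_1$ is a $G$-conjugacy. ∎

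Fix the data of Theorem C and put $h_0=\min(h,1)$. Everything below applies equally with $X$ and $Y$ exchanged.

## 3. Charts and codes

A *truncation* $\bar A$ retains finitely many letters of each $A_i$. It merges the others, if any, into a star $*_i$ carrying their total probability. An edit of a truncated word may only replace retained letters by retained letters. Write $u\preceq x$ if $u$ is obtained from $x$ by restricting to some sites and truncating. For finite alphabets, truncations can be ignored.

If $|\Sigma|=1$, fix a letter $a_0$ retained by every truncation. A word is *admissible* unless all its letters equal $a_0$. Make a similar choice for $B$. If the environment is free, every word is admissible. Write $A^T_+$ for the set of admissible words.

**Charts.** Let $T'\subset T$ be finite sets with an environment pattern, and let $\bar B$ be a truncation. A *chart* from $X$ to $Y$ consists of a finite set $D\subset A^T_+$ partitioned into *cells*, a partition of $\bar B^{T'}$ into *shells*, and a map $f:D\to\bar B^{T'}$, such that:

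- **(C1)** Any two words in a shell are $\Lambda$-edits of each other.
- **(C2)** $f$ maps each cell bijectively onto a shell, and $p(x)/q(f(x))$ is constant on the cell.
- **(C3)** $p(f^{-1}(y))\le p(A_+^T)\,q(y)$ for every $y$.

In particular, two words in a cell are $\Lambda$-edits of each other.

**Codes.** A *shape* is a pair of finite sets $T'\subset T\subset G$ with an environment pattern and a chart. A *tile* $t$ is a shape together with an element $g\in G$. We also write $t=gT$ and $t'=gT'$, and denote the translated chart by $f_t:D_t\to\bar B^{t'}$.

A *code* from $X$ to $Y$ has finitely many shapes, with a common output truncation. It assigns equivariantly to every configuration $x$ a family $\tau(x)$ of disjoint tiles. Each $t\in\tau(x)$ matches the environment and has $x_t$ admissible. We require:

- **(K1)** There are a finite set $W\ni e$ and an *input truncation* of $A$, retaining every letter occurring in the sets $D_t$, such that whether $t\in\tau(x)$ depends only on the environment and the truncated word on $tW$.
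- **(K2)** If $t\in\tau(x)$, replacing $x_t$ by another admissible word does not change $\tau(x)$.

Put $J(x)=\{t\in\tau(x):x_t\in D_t\}$. The *output* of the code is $f_t(x_t)$ on $t'$, for each $t\in J(x)$. Elsewhere it is undefined.

For finite $U\subset G$, let $\tau_U(x)$ and $J_U(x)$ consist of the tiles in $\tau(x)$ and $J(x)$ with $tW\subset U$. They depend only on the truncated word on $U$. The code has *complexity at most $\kappa$* if
$$H(\tau_U,J_U)\le\kappa|U|$$
for every finite $U$ and every fixed environment on $U$.

We will use two consequences of the definitions.

**Independence.** Given the environment and $\tau_U(x)=\tau$, the words $x_t$, $t\in\tau$, are independent with laws $p(\,\cdot\mid A_+^t)$. Indeed, by (K2) the conditioning event is the product of the sets $A^t_+$ with an event on the remaining sites. Likewise, $x_t$ has this law given the environment and the event $t\in\tau(x)$.

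**Domination.** Let $F\ni e$ be finite. Let $E\subset Y$ depend only on the environment and the output truncation of $y_F$. Then
$$\mu\{x:\ \exists\, t\in J(x),\ F\subset t',\ f_t(x_t)\in E\}\le\nu(E).\tag{1}$$
To see this, condition on the environment and on the tile containing $F$, and apply (C3).

## 4. Inverting a code on a finite block

Fix $0<\varepsilon\le1/4$. A pair $T'\subset T$ with an environment pattern and $n=|T|$ is *$\delta$-balanced* if each $i\in\Sigma$ occurs $\pi_in\pm\delta n$ times in $T$ and $(1-\varepsilon)\pi_in\pm\delta n$ times in $T'$.

**Lemma 3.** *Let $\Theta$ be a code from $Y$ to $X$, with charts $f_t$ and complexity at most $h_0\varepsilon^2/4$. Let $\bar B$ be at least as fine as its input truncation, and let $s\in\mathbb N$. There are $\delta>0$ and $n_0$ with the following property.*

*Every $\delta$-balanced pair $T'\subset T$ with $|T|\ge n_0$ has a chart $\chi:D\to\bar B^{T'}$ from $X$ to $Y$ and a set $D^0\subset D$ with $p(D^0)\ge1-4\varepsilon$, such that for $x\in D^0$ and $y=\chi(x)$:*

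*(a) Every $\Lambda$-edit of $y$ at no more than $s$ sites lies in the shell of $y$.*

*(b) For each $t\in J_{T'}(y)$ we have $f_t(y_t)\preceq x$. If $y'$ is obtained by moving $y_t$ within its cell, there is $x'$ in the cell of $x$ with*
$$\chi(x')=y',\qquad x'-x=f_t(y'_t)-f_t(y_t).$$

**Proof.** Enlarge $s$ so that it bounds the sizes of the shapes of $\Theta$. Write $U=T'$, $R=T\setminus U$ and $n=|T|$. All $o(1)$ terms refer to $n\to\infty$ and are uniform over balanced pairs.

**Step 0: entropy estimates.** Let $\bar h<\infty$ be the mean entropy of the truncated vectors $q_i$. Choose a truncation of $A$ with mean entropy greater than $\max\{(1-\varepsilon)\bar h,\ h_0/2\}$.

Let $\mathsf N_T(v)$ and $\mathsf N_R(v)$ be the finite numbers of words of weight $v$ in $A^T$ and $A^R$. Rearranging letters among sites with the same environment symbol preserves weight. A word has at least as many such rearrangements as its truncation.

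By the law of large numbers and Stirling's formula, for small enough $\delta$ there is $c>0$ such that
$$\mathsf N_R(p(x_R))\ge e^{h_0\varepsilon n/2},\qquad q(y)\,\mathsf N_T(p(x))\ge e^{cn}\tag{2}$$
with probability $1-o(1)$. Here $x\in A^T$ has law $p$, $y\in\bar B^U$ has law $q$, and their coupling is arbitrary. We also take $\delta\le\varepsilon\min_i\pi_i/4$.

**Step 1: a coupling.** Draw $y\in\bar B^U$ with law $q$, and put $\sigma=(\tau,J)=(\tau_U(y),J_U(y))$. Let $\bar A$ be the output truncation of $\Theta$. For a tile $t$, define
$$\nu_t(a)=q(f_t^{-1}(a))/q(B^t_+),\qquad a\in\bar A^{t'}.$$
By (C3), $\nu_t\le p$. By (C2), $\nu_t/p$ is constant on each shell.

Construct $u\in A^U$ as follows, making all draws independently.

- For $t\in J$, put $a_t=f_t(y_t)$.
- For $t\in\tau\setminus J$, draw $a_t$ from the normalization of $p-\nu_t$.
- For $t\in\tau$, draw $u_{t'}$ from $p$ conditioned to have truncation $a_t$.
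- Draw all remaining letters from $p$.

By the independence property, $u$ has law $p$ and is independent of $\tau$. Given $(\tau,u)$, the events $t\in J$ are independent with probabilities $(\nu_t/p)(a_t)$.

Split $[0,1)$ into intervals of lengths $\Pr(\tau)$. Subdivide each, in a fixed order, in the proportions $\Pr(J\mid\tau,u)$. This gives intervals $\Delta(\sigma,u)$ of lengths $\Pr(\sigma\mid u)$. The interval $\Delta(\sigma,u)$ is unchanged when $u$ is edited by moving the words $a_t$, $t\in\tau$, within their shells.

Independently of $(y,u)$, draw a number $w$ distributed as the weight of a $p$-random word in $A^R$. Split $[0,1)$ into $\mathsf N_R(w)$ equal intervals $\Delta_z$, indexed in a fixed order by the words $z\in A^R$ of weight $w$. Draw a uniform point of $\Delta(\sigma,u)$, and let $z$ index the interval containing it.

Given $(u,w)$, this point is uniform on $[0,1)$. Therefore $x=(u,z)$ has law $p$ on $A^T$.

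Let $\mathcal D$ be the event $\Delta_z\subset\Delta(\sigma,u)$. Given $(y,u,w)$, it fails with probability at most
$$\frac{2}{\mathsf N_R(w)\Pr(\sigma\mid u)}.$$
Since $H(\sigma\mid u)\le h_0\varepsilon^2n/4$, Markov's inequality gives $\Pr(\sigma\mid u)\ge e^{-h_0\varepsilon n/4}$ with probability at least $1-\varepsilon$. With (2), this yields
$$\Pr(\mathcal D)\ge1-\varepsilon-o(1).\tag{3}$$

Put $\gamma=p(x)/q(y)=w\,p(u)/q(y)$, and let $\lambda_y$ be its conditional law given $y$. Let $[y]$ be the set obtained by moving the words $y_t$, $t\in J$, within their cells. By (K2), $\sigma$ is constant on $[y]$. By (C1) and (C2), so is $\lambda_y$.

Define $k(y,\gamma)=\lambda_y(\gamma)/\gamma$. The weight $v=p(x)=\gamma q(y)$ has probability $v\,\mathsf N_T(v)$, so
$$k(y,\gamma)=\Pr(y\mid v)\,\mathsf N_T(v).\tag{4}$$
The event $\Pr(y\mid v)<q(y)/n$ has probability at most $1/n$. By (2), $k(y,\gamma)\to\infty$ in probability. Hence
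$$\rho:=\sum_{y,\gamma}q(y)\min\{\gamma,\lambda_y(\gamma)\}=\mathbb E\min\{1,1/k\}=o(1).\tag{5}$$

**Step 2: a matching.** A *slot* is a triple $(y,\gamma,j)$ with $j$ an integer and $1\le j\le k(y,\gamma)$. Its weight is $\gamma q(y)$. By (4), there are at most $\mathsf N_T(v)$ slots of weight $v$. We construct a weight-preserving injection $\iota$ from the slots into $A^T$.

For a word $x=(u,z)$, there is at most one $\sigma=(\tau,J)$ with $\Delta_z\subset\Delta(\sigma,u)$. If there is one, let $[x]$ be the set of edits of $x$ that move the words $a_t$, $t\in J$, within their shells. These edits preserve $\Delta(\sigma,u)$, so any two sets $[x]$ are equal or disjoint.

On $\mathcal D$ there is a bijection $b:[y]\to[x]$. It sends $y'$ to the unique word of $[x]$ whose truncation on $t'$ is $f_t(y'_t)$ for every $t\in J$. This bijection depends only on the two classes, and $p(b(y'))=\gamma q(y')$ by (C2).

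For a pair $\eta=([y],\gamma)$ and a class $\xi=[x]$, put
$$m(\eta,\xi)=\Pr(\mathcal D,\eta,\xi),\qquad m(\eta)=\sum_\xi m(\eta,\xi),\qquad c(\eta)=\gamma\, q([y]).$$
Call $\eta$ and $\xi$ neighbours if $m(\eta,\xi)>0$. In that case $p(\xi)=c(\eta)$. Each $\eta$ has finitely many neighbours, since each of them contains a word of weight $\gamma q(y)$.

As $\sum_\eta m(\eta,\xi)\le p(\xi)$, any finite set $\mathcal E$ of pairs has at least
$$\sum_\xi\sum_{\eta\in\mathcal E}\frac{m(\eta,\xi)}{p(\xi)}=\sum_{\eta\in\mathcal E}\frac{m(\eta)}{c(\eta)}$$
neighbours. Hall's marriage theorem therefore assigns $\lfloor m(\eta)/c(\eta)\rfloor$ neighbours to each $\eta$, using no class twice. This number is at most $k(y,\gamma)$.

For $y'\in[y]$, send the slot $(y',\gamma,j)$ to $b(y')$ in the $j$th class assigned to $([y],\gamma)$, if that class exists. Call these slots *matched*. By (3) and (5), their total weight is at least
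$$\Pr(\mathcal D)-\rho\ge1-\varepsilon-o(1).$$
There are enough words of each weight to extend this map to a weight-preserving injection $\iota$ on all slots.

**Step 3: shells.** Let $\mathbf v(y)\in\mathbb Z^d$ record the following counts:

- the occurrences of each letter of $\bar B$ in $y$;
- the tiles of each shape in $\tau\setminus J$;
- the tiles in $J$ of each shape and each content.

The dimension $d$ does not depend on $T$. By (K1), changing one letter changes each coordinate by at most a constant $C$.

Fix an integer $\ell\ge2dCs/\varepsilon$, and partition $\mathbb Z^d$ into cubes of side $\ell$. Call $y$ *interior* if the sup-norm ball of radius $Cs$ about $\mathbf v(y)$ lies in one cube. By averaging over translates of the grid, we may choose it so that $y$ is interior with probability at least $1-\varepsilon$.

Put $y$ and $y'$ in the same shell if they are $\Lambda$-edits of each other and $\mathbf v(y),\mathbf v(y')$ lie in the same cube. Then (C1) holds, and (a) holds for interior words.

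We claim that
$$\|\lambda_y-\lambda_{y'}\|_1=o(1)\quad\text{uniformly for $y,y'$ in the same shell.}\tag{6}$$

First, for each fixed $r\in\Gamma_p$, the laws of $rw$ and $w$ are at distance $o(1)$. It suffices to check this for $r=p_i(a)/p_i(a')$. In a random word on $R$, condition on the set of sites carrying $a$ or $a'$, and on all other letters. The number of occurrences of $a$ is binomial, with a number of trials tending to infinity in probability. Shifting this binomial law by one changes it by $o(1)$ in total variation, and multiplies the weight by $r$.

Next, given $y$, the weight $p(u)$ is a product of independent factors. There is one for each tile in $\tau$ and one for each site of $U$ outside the sets $t'$. Their laws belong to a fixed finite list, and their multiplicities are linear functions of $\mathbf v(y)$. In particular, $\lambda_y$ depends only on $\mathbf v(y)$.

For $y,y'$ in one shell, couple $u,u'$ by pairing off all but boundedly many of these factors. The law of
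$$r=\frac{p(u)}{p(u')}\cdot\frac{q(y')}{q(y)}$$
then belongs to a finite list independent of $T$. The first ratio lies in $\Gamma_p$, and the second lies in $\Lambda\le\Gamma_p$. Since $w$ is independent of these variables, dominated convergence proves (6).

At most $\ell^d$ distinct laws $\lambda_y$ occur in a shell $V$. By (6), their pointwise minimum $\lambda_V=\min_{y\in V}\lambda_y$ has mass $1-o(1)$.

**Step 4: cells.** For each shell $V$, each $\gamma$, and each positive integer $j\le(1-\varepsilon)\lambda_V(\gamma)/\gamma$, form the cell
$$\{\iota(y,\gamma,j):y\in V\},\qquad\text{and put}\quad \chi(\iota(y,\gamma,j))=y.$$
These cells satisfy (C2). Their total weight is at least $(1-\varepsilon)(1-o(1))-\rho$.

Each cell has weight at most $\rho$, because $\gamma\le\lambda_y(\gamma)$ for all $y\in V$. Discard the cell containing the inadmissible word, if there is one. Then keep finitely many cells, whose union $D$ has weight at least $1-\varepsilon-o(1)$. Since $p(\chi^{-1}(y))\le(1-\varepsilon)q(y)$, condition (C3) holds for large $n$.

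Let $D^0\subset D$ consist of the images of matched slots with $y$ interior. Then $p(D^0)\ge1-3\varepsilon-o(1)$, and (a) holds on $D^0$.

Finally, let $x=\iota(y,\gamma,j)\in D^0$, and let $y'$ be as in (b). It is a $\Lambda$-edit of $y$ at no more than $s$ sites, so it lies in the same shell. Thus $x'=\iota(y',\gamma,j)$ lies in the cell of $x$. Since $y'\in[y]$, we have $x=b(y)$ and $x'=b(y')$ for the same bijection $b$. This proves (b). ∎

## 5. From blocks to codes

A finite set $T\subset G$ is *$(K,\zeta)$-invariant* if $gK\subset T$ for at least $(1-\zeta)|T|$ elements $g\in T$. We use the Ornstein–Weiss quasi-tiling theorem and Rokhlin lemma in the following form; see [OW] or [KL, Chapter 4].

> For every finite $K\subset G$ and $\zeta>0$, there is a finite family of $(K,\zeta)$-invariant sets with two properties.
>
> (i) Every sufficiently invariant finite set contains disjoint left translates of members of the family that cover at least a proportion $1-\zeta$ of it.
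>
> (ii) Every free probability-preserving action admits a measurable equivariant choice of disjoint left translates that covers $e$ with probability at least $1-\zeta$.

The family does not depend on the action. Its members are the large subsets of finitely many Følner sets that arise when the quasi-tiles are made disjoint.

We also use mass transport: $\mathbb E\sum_g a(e,g)=\mathbb E\sum_g a(g,e)$ for an equivariant, absolutely summable random kernel $a$.

**Proposition 4.** *Let $\varepsilon,\Theta,\bar B$ be as in Lemma 3. Let $F\ni e$ be finite and let $\kappa>0$. There is a code from $X$ to $Y$ of complexity at most $\kappa$, whose charts are supplied by Lemma 3 with $s\ge|F|$, such that*
$$E=\{x:\ \exists\,t\in\tau(x),\ F\subset t',\ x_t\in D_t^0\}$$
*has measure at least $1-6\varepsilon$.*

**Proof.** If $|\Sigma|=1$, enlarge $F$ so that $p(a_0)^{|F|}\le\varepsilon/4$. Obtain $\delta,n_0$ from Lemma 3.

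*Choosing the shapes.* Given $K\supset F$ and $\zeta<\varepsilon$, property (i) shows that every sufficiently invariant $T$ has a $(K,\zeta)$-invariant subset $T'$ with $|T'|/|T|=1-\varepsilon\pm\zeta$. One takes a union of some of the small translates. Choose the family in (ii) to consist of such sets $T$. We may require them to be $(K,\zeta)$-invariant and to have size at least $\max\{n_0,\,2\log3/\kappa\}$.

If $K$ is large and $\zeta$ is small, every equivariant choice as in (ii) satisfies
$$\Pr(F\subset t'\text{ for some $\delta$-balanced tile }t)>1-3\varepsilon/2.\tag{7}$$
Without the balance requirement, mass transport gives the lower bound $(1-\zeta)^2(1-\varepsilon-\zeta)$.

To obtain balance, fix $\alpha>0$. By the mean ergodic theorem, there is a finite set $L$ such that the frequency $a_i(g)$ of $i$ in $gL$ satisfies $\mathbb E|a_i(e)-\pi_i|\le\alpha$. If $K\supset L$, the count of $i$ in $t$ differs from $\pi_i|t|$ by at most
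$$\sum_{g\in t}|a_i(g)-\pi_i|+\zeta|t|.$$
The same bound holds for the deviation of the count in $t'$ from $\pi_i|t'|$. Divide it by $|t|$ and evaluate it at the tile covering $e$. By mass transport, its expectation is at most $\alpha+\zeta$. Markov's inequality now gives (7).

We will choose the tiles as a function of a free finite-valued process. Approximate the finitely many sets defining this choice by cylinder sets, then delete overlapping and unbalanced tiles. This gives a finite-range rule $\tau^0$, defined on every configuration, that still satisfies (7). Give its shapes the charts from Lemma 3.

*Free environment.* Use the environment as the process and put $\tau=\tau^0$. Conditions (K1) and (K2) are immediate. Given the environment, only membership in $J$ is random, so the complexity is at most $\log2/\min|T|\le\kappa$.

*Trivial environment.* Let $K_0=\bigcup_TT^{-1}T$, the union being over our family. Take a large finite set $L_0$, and put
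$$L_1=L_0K_0,\qquad L_2=L_1\cup\{g_*\},\qquad\text{where }g_*\notin L_1L_1^{-1}L_1 .$$
The left stabilizer of $L_2$ is trivial. Indeed, if $gL_2=L_2$, then $gL_1$ meets $L_1$, so $g\in L_1L_1^{-1}$. Hence $gg_*\notin L_1$, which forces $gg_*=g_*$.

Call $g$ a *marker* if $x\equiv a_0$ on $gL_2$. For $g_1\ne e$, the event that $g$ is a marker and $g_1g$ is not has probability at least $p(a_0)^{|L_2|}(1-p(a_0))$. Infinitely many of these events are independent. Thus the marker process is free, and we use it to define $\tau^0$.

A tile $t\in\tau^0$ is *safe* if $x_t$ is admissible. A site $g$ is *dangerous* if $gL_0$ meets no safe tile and $x\equiv a_0$ on $gL_0$. Let $\tau(x)$ consist of the safe tiles that avoid $gL_2$ for every dangerous $g$. This rule satisfies (K1).

To check (K2), replace the word on $t\in\tau(x)$ by another admissible word. Suppose $gL_2$ meets $t$. Then $g$ is not dangerous, and there are two cases.

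- The set $gL_0$ meets a safe tile. That tile lies in $gL_2$ and carries an admissible word both before and after the change.
- The set $gL_0$ meets no safe tile. Then it contains a letter other than $a_0$, which is not changed.

In both cases $g$ is a marker neither before nor after the change. So the markers, $\tau^0$ and the safe tiles are unchanged. The dangerous sites depend only on the safe tiles and the letters outside them. Hence $\tau$ is unchanged.

A tile containing $F$ is unsafe only if $x\equiv a_0$ on $F$, which has probability at most $\varepsilon/4$. Every tile containing $e$ lies in $K_0$. The probability that $K_0$ meets $gL_2$ for some dangerous $g$ is at most
$$|K_0|\,(|L_0||K_0|+1)\,p(a_0)^{|L_0|},$$
which is below $\varepsilon/4$ when $L_0$ is large.

Choose $W$ large enough that the markers in $U$ determine all $t\in\tau^0$ with $tW\subset U$. Each such tile is either outside $\tau$, in $\tau\setminus J$, or in $J$. The complexity is therefore at most
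$$H(1_{\{e\text{ is a marker}\}})+\log3/\min|T|,$$
which is at most $\kappa$ when $L_0$ is large.

*Conclusion.* In both cases, with probability at least $1-2\varepsilon$, some $t\in\tau(x)$ has $F\subset t'$. Given the environment and this tile, $x_t\in D^0_t$ with probability at least $1-4\varepsilon$. ∎

## 6. Proof of Theorem C

Put $\varepsilon_k=2^{-k-1}$. Let $\Theta_0$ be the code from $Y$ to $X$ with no tiles. Apply Proposition 4 repeatedly to obtain codes $\Theta_k$, from $X$ to $Y$ for odd $k$ and from $Y$ to $X$ for even $k$. At step $k$, use $\varepsilon_k$, the preceding code $\Theta_{k-1}$, and $\kappa=h_0\varepsilon_{k+1}^2/4$.

Choose the sets $F_k$ and the output truncations so that:

- $F_k\uparrow G$, and along each parity the truncations increase and eventually retain every letter;
- $F_k\supset tW_{k-1}$ for every possible tile $t\ni e$ of $\Theta_{k-1}$;
- the output truncation of $\Theta_k$ is at least as fine as the input truncation of $\Theta_{k-1}$.

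Let $E_k$ be the resulting set, of measure at least $1-6\varepsilon_k$. The output of $\Theta_k$ on $F_k$ determines membership in $E_{k-1}$, together with the corresponding tile and its content.

For $x\in E_k$, let $t_k(x)$ be its tile at $e$ and $f_k(x)$ the output on that tile. Let $C_k(x)$ be the set of configurations obtained by moving $x_{t_k}$ within its cell. By (K2), they all have the same tile at $e$, so $f_k$ is defined on $C_k(x)$.

**Claim.** *Suppose $x\in E_k\cap E_{k+2}$ and $y=f_{k+2}(x)\in E_{k+1}$. Then*
$$f_{k+1}(y)\preceq x,\qquad f_k(x)\preceq y.\tag{8}$$
*Moreover, $C_k(x)\subset C_{k+2}(x)$, and*
$$f_{k+2}(x')-f_{k+2}(x)=f_k(x')-f_k(x)\qquad(x'\in C_k(x)).\tag{9}$$

*Proof.* Write $t_{k+1}=t_{k+1}(y)$. Since $t_{k+1}W_{k+1}\subset F_{k+2}\subset t'_{k+2}$, Lemma 3(b) for $\Theta_{k+2}$ applies to this tile. It gives $f_{k+1}(y)\preceq x$.

Therefore $\Theta_k$ finds the same tile $t_k$, with the same content, in $f_{k+1}(y)$ as in $x$. Lemma 3(b) for $\Theta_{k+1}$ gives $f_k(x)\preceq y$. For $x'\in C_k(x)$, it also gives $y'\in C_{k+1}(y)$ with
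$$f_{k+1}(y')-f_{k+1}(y)=x'-x,\qquad y'-y=f_k(x')-f_k(x).$$
Apply Lemma 3(b) for $\Theta_{k+2}$ to this $y'$. We obtain $x''\in C_{k+2}(x)$ with $f_{k+2}(x'')=y'$ and $x''-x=x'-x$. Thus $x''=x'$, which proves the claim. ∎

By (1) and Borel–Cantelli, for almost every $x\in X$ the hypothesis of the claim holds for all large odd $k$. Under that hypothesis, $f_{k+2}(x)$ has no stars on $t_{k+1}\supset F_{k+1}$, since its content there lies in the domain of a chart. By (8), at every site the outputs of the odd codes eventually equal one fixed letter. Call the resulting configuration $\theta(x)$.

The map $\theta$ is equivariant and fixes the environment. By (1) and Fatou's lemma, $\mu(\theta^{-1}E)\le\nu(E)$ for every set $E$ specifying finitely many letters and environment symbols. The sets specifying a given finite set of sites partition $Y$, so equality holds. Thus $\theta$ preserves measure. The even codes similarly define a measure-preserving map $\theta':Y\to X$.

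For large odd $k$ we have $f_{k+2}(x)\preceq\theta(x)$. So (8) gives $f_{k+1}(\theta(x))\preceq x$, and hence $\theta'\theta=\mathrm{id}$ almost everywhere. Symmetrically, $\theta\theta'=\mathrm{id}$.

Now let $y'$ be any $\Lambda$-edit of $\theta(x)$. For large odd $k$, this edit takes place inside $F_k$ and involves only retained letters. By Lemma 3(a) and (C2), there is $x'\in C_k(x)$ with
$$f_k(x')-f_k(x)=y'-\theta(x).$$
By (9), the same $x'$ satisfies this equation for every larger odd index. Therefore $\theta(x')=y'$, and $x'$ is a $\Lambda$-edit of $x$.

Null sets have null saturation under edits. So, for almost every $x$, we also have $\theta'(y')=x'$. Thus $\theta'$ maps $\mathcal R_Y^\Lambda$ into $\mathcal R_X^\Lambda$. The symmetric argument applies to $\theta$, and Theorem C follows. ∎

## 7. Proof of Theorem B

The product state is the only invariant normal state of a Bernoulli action. Indeed, the translates of a finitely supported tensor converge weakly to its expectation. So every conjugacy preserves the product states.

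We may therefore consider one algebra, with one state and one $G$-action, having two decompositions
$$M=\overline{\bigotimes}_{g\in G}N_g=\overline{\bigotimes}_{g\in G}P_g .$$
The point spectrum of its modular operator equals both $\Gamma(\varphi)$ and $\Gamma(\psi)$. We will prove
$$2S(\varphi)-S_Z(\varphi)\le2S(\psi)-S_Z(\psi).\tag{10}$$
Symmetry then gives equality. Applied to the centres, which are Bernoulli actions with abelian bases, this equality gives $S_Z(\varphi)=S_Z(\psi)$. Hence $S(\varphi)=S(\psi)$ as well.

### 7.1. Mutual information across the commutant

Represent $M$ standardly, with state vector $\Omega$ and modular conjugation $\mathcal J$. Let $\mathcal A,\mathcal B\subset M$ be unital von Neumann subalgebras, at least one of them finite-dimensional. Then
$$a\otimes b\longmapsto\langle ab\,\Omega,\Omega\rangle$$
is a normal state on $\mathcal A\otimes\mathcal J\mathcal B\mathcal J$. Let $I(\mathcal A:\mathcal B)$ be its relative entropy with respect to the product of its marginals.

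Relative entropy decreases under restriction, is additive for tensor products, and converges along increasing subalgebras with weakly dense union [OP, Chapter 5].

Choose increasing finite-dimensional unital subalgebras $N^r\subset N$ and $P^s\subset P$ with weakly dense unions. Write $N^r_K=\bigotimes_{g\in K}N_g^r$, and similarly for $P$. The standard representation factorizes along each tensor decomposition. Hence, for finite $K,L\subset G$,
$$I(N^r_K:M)=|K|\,\alpha_r,\qquad I(M:P^s_L)=|L|\,\beta_s\tag{11}$$
for finite constants $\alpha_r,\beta_s$.

The corresponding state on $N\,\overline\otimes\,N^{\mathrm{op}}$ has density $\sum_c\pi_c|\xi_c\rangle\langle\xi_c|$, where $\xi_c=\sum_a\sqrt{p_c(a)}\,a\otimes\bar a$. Its relative entropy with respect to the product of its marginals is
$$\sum_c\pi_c\log\pi_c-2\sum_{c,a}\pi_cp_c(a)\log\big(\pi_cp_c(a)\big).$$
Consequently,
$$\alpha_r\uparrow2S(\varphi)-S_Z(\varphi),\qquad \beta_s\uparrow2S(\psi)-S_Z(\psi).\tag{12}$$

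Put $I_{r,s}(K,L)=I(N_K^r:P_L^s)$, and regard $(K,L)$ as a finite subset of $G\sqcup G$. If $\mathsf S(K,L)$ is the von Neumann entropy of the joint state, then
$$I_{r,s}(K,L)=|K|\,S(\varphi|_{N^r})+|L|\,S(\psi|_{P^s})-\mathsf S(K,L).$$
By strong subadditivity [LR], $I_{r,s}$ is *supermodular*. For a set function $\mathsf I$, this means that
$$\mathsf I(D\mid C):=\mathsf I(D\cup C)-\mathsf I(C)$$
increases with $C$, among sets disjoint from $D$.

### 7.2. Averaging over the amenable kernel

Put $Q=G/G_0$ and choose a section $\varsigma:Q\to G$. For finite $K,L\subset Q$, define
$$\bar I_{r,s}(K,L)=\lim_F\frac{I_{r,s}\big(F\varsigma(K),F\varsigma(L)\big)}{|F|},$$
where $F$ runs through a right Følner sequence of $G_0$.

The limit exists and is independent of the sequence, by the Ornstein–Weiss subadditive lemma [KL, Chapter 4]. Indeed, $F\mapsto\mathsf S(F\varsigma(K),F\varsigma(L))$ is nonnegative, left invariant and subadditive. One site changes $\mathsf S$ by a bounded amount, so adding a multiple of $|F|$ also makes this function increasing.

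Changing the section changes only $o(|F|)$ sites, so it does not affect the limit. Since $gF\varsigma(K)=(gFg^{-1})\,g\varsigma(K)$, the function $\bar I_{r,s}$ is $Q$-invariant. It is supermodular, is increasing in $K,L,r,s$, and vanishes if $K$ or $L$ is empty. Moreover,
$$\begin{aligned}\bar I_{r,s}(K,L)&\uparrow|K|\,\alpha_r&&\text{as }s\to\infty,\ L\uparrow Q,\\ \bar I_{r,s}(K,L)&\uparrow|L|\,\beta_s&&\text{as }r\to\infty,\ K\uparrow Q.\end{aligned}\tag{13}$$

We verify the first line; the second is symmetric. The upper bound follows from (11). For the lower bound, fix $\zeta>0$ and choose $s$ and a finite $L_0\subset G$ with $I_{r,s}(\{e\},L_0)>\alpha_r-\zeta$. If $L$ contains the image of $\varsigma(K)L_0$, then $gL_0\subset F\varsigma(L)$ for all but $o(|F|)$ elements $g\in F\varsigma(K)$. Supermodularity makes $I_{r,s}$ superadditive in its first argument. Therefore $\bar I_{r,s}(K,L)\ge|K|(\alpha_r-\zeta)$.

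### 7.3. A tree inequality

Fix an invariant random tree on $Q$, and write $v\sim w$ for adjacency. Let $\mathsf I$ be an invariant supermodular function on the finite subsets of $Q\sqcup Q$, with $\mathsf I(\varnothing)=0$.

Suppose each $u\in Q\sqcup Q$ is assigned a nonempty subtree $\mathcal S_u$, measurably and equivariantly. Assume $\mathcal S_u\subset uQ_*$ for some fixed finite set $Q_*$, where $u$ is read as an element of $Q$. Put
$$K_v=\{u:v\in\mathcal S_u\},\qquad \mathcal F(\mathcal S)=\mathbb E\Big[\mathsf I(K_e)-\frac12\sum_{w\sim e}\mathsf I(K_e\cap K_w)\Big].$$
The sum has boundedly many nonzero terms.

**Lemma 5.** *If $\mathcal S$ and $\mathcal S'$ are two such assignments and $\mathcal S_u\subset\mathcal S'_u$ for all $u$, then $\mathcal F(\mathcal S)\le\mathcal F(\mathcal S')$.*

**Proof.** We can enlarge the subtrees in boundedly many layers. So assume that every vertex of $\mathcal S'_u\setminus\mathcal S_u$ is adjacent to $\mathcal S_u$. For adjacent $w,v$, put
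$$D_{wv}=\{u:\ w\in\mathcal S_u,\ v\in\mathcal S'_u\setminus\mathcal S_u\}.$$
There are no cycles, so each new vertex has exactly one old neighbour, and no two new vertices are adjacent. Hence
$$K'_v=K_v\sqcup\bigsqcup_{w\sim v}D_{wv},\qquad K'_v\cap K'_w=(K_v\cap K_w)\sqcup D_{wv}\sqcup D_{vw}.$$

By supermodularity, the vertex term at $v$ increases by at least $\sum_{w\sim v}\mathsf I(D_{wv}\mid K_v)$. The edge term at $\{v,w\}$ increases by
$$\mathsf I(D_{wv}\mid K_v\cap K_w)+\mathsf I\big(D_{vw}\mid(K_v\cap K_w)\cup D_{wv}\big).$$
Since $D_{wv}\subset K_w$, this is at most $\mathsf I(D_{wv}\mid K_v)+\mathsf I(D_{vw}\mid K_w)$.

Mass transport gives
$$\mathbb E\sum_{w\sim e}\mathsf I(D_{we}\mid K_e)=\mathbb E\sum_{w\sim e}\mathsf I(D_{ew}\mid K_w).$$
So the expected vertex increase is at least half the expected sum of the edge increases. ∎

### 7.4. Conclusion

Choose finite symmetric sets $Q_n\uparrow Q$. Let $B_n(v)$ be the subtree reached from $v$ by at most $n$ tree edges, each of the form $\{g,gq\}$ with $q\in Q_n$. Then $B_0(v)=\{v\}$ and $B_n(v)\uparrow Q$. Also $u\in B_n(v)$ if and only if $v\in B_n(u)$.

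Use the subtrees $B_m(u)$ on the first copy of $Q$ and $B_n(u)$ on the second. When $m=0$, every edge term vanishes, because its first argument is empty. For $r'\ge r$, monotonicity in $r$ and Lemma 5 therefore give
$$\begin{aligned}\mathbb E\,\bar I_{r,s}(\{e\},B_n(e))\le\mathbb E\Big[&\bar I_{r',s}\big(B_m(e),B_n(e)\big)\\&-\frac12\sum_{w\sim e}\bar I_{r',s}\big(B_m(e)\cap B_m(w),\ B_n(e)\cap B_n(w)\big)\Big].\end{aligned}$$

Let $m,r'\to\infty$ with $n,s$ fixed. The number of nonzero terms stays bounded, and each is at most $\beta_s|B_n(e)|$. By (13), the right side tends to
$$\beta_s\,\mathbb E\Big[|B_n(e)|-\frac12\sum_{w\sim e}|B_n(e)\cap B_n(w)|\Big].$$
By mass transport, the subtracted term has the same expectation as the number of edges of the finite tree $B_n(e)$. That number is $|B_n(e)|-1$. Thus
$$\mathbb E\,\bar I_{r,s}(\{e\},B_n(e))\le\beta_s .$$
Letting $n,s\to\infty$ and using (13) gives $\alpha_r\le\lim_s\beta_s$. By (12), this proves (10), and Theorem B follows. ∎
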